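# Conformal welding of critical Gaussian multiplicative chaos, and of chaos measures with different parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that critical Gaussian multiplicative chaos on the circle can almost surely be conformally welded to arc length, and that the welding is unique. This settles the critical case left open by Astala, Jones, Kupiainen and Saksman. More generally, any two chaos measures with parameters in $[0,\sqrt2]$, not both critical and coupled arbitrarily, have a unique welding for all relative rotations outside a set of Hausdorff dimension less than one. For distinct positive parameters this was known only when both are small. We also show that the critical weldings are limits of the subcritical ones.

## 1. Introduction

Let $X_{\mathbb T}$ be the Gaussian field on the unit circle $\mathbb T$ with covariance $\log(1/|z-z'|)$. For $0\le\gamma<\sqrt2$ let
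$$\mathcal M_\gamma=e^{\gamma X_{\mathbb T}-\gamma^2\mathbb EX_{\mathbb T}^2/2}\,|dz|/2\pi$$
be its chaos measure. (The Liouville quantum gravity parameter is $\sqrt2\gamma$.) Aru, Powell and Sepúlveda [APS] showed that
$$\frac{\mathcal M_\gamma}{1-\gamma^2/2}\longrightarrow \mathcal M_{\sqrt2}\quad\text{in probability as }\gamma\uparrow\sqrt2,\tag{1}$$
where $\mathcal M_{\sqrt2}$ is a constant multiple of the critical chaos. See [P, §3] for a proof covering general fields. All these measures are almost surely *diffuse*, meaning non-atomic with full support [RV, DRSV].

For a diffuse probability measure $\mu$ on $\mathbb T$, let $\psi_\mu:\mathbb R/\mathbb Z\to\mathbb T$ be the orientation-preserving homeomorphism with $\psi_\mu(0)=1$ that pushes Lebesgue measure to $\mu$.

A *welding* of two orientation-preserving homeomorphisms $\psi_1,\psi_2:\mathbb R/\mathbb Z\to\mathbb T$ is a pair of conformal maps $f_+,f_-$, from the inside and outside of $\mathbb T$ onto the two sides of a Jordan curve, such that
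$$f_+\circ\psi_1=f_-\circ\psi_2=:\Gamma .$$
It is *normalised* if $f_+(0)=0$ and $f_-(z)=z+O(1)$ at infinity. A curve is *removable* if every homeomorphism of the sphere that is conformal off the curve is Möbius. A welding whose curve is removable is unique up to Möbius maps.

### Previous results

- **Chaos against arc length.** Astala, Jones, Kupiainen and Saksman [AJKS] proved existence and uniqueness for $\gamma<\sqrt2$ and raised the critical case as a problem. Tecu [T] treated a different measure, whose parameter depends on the scale and increases very slowly to $\sqrt2$.
- **Equal parameters, independent fields.** Sheffield [S] showed that subcritical quantum surfaces weld to SLE. Holden and Powell [HP] obtained the critical case and $\mathrm{SLE}_4$, which is removable by Kavvadias, Miller and Schoug [KaMS]. The existence proofs rest on an exact coupling with SLE.
- **Different parameters.** This is Problem 6.11 in the survey of Gwynne, Holden and Sun [GHS]. For independent fields, Kupiainen, McAuley and Saksman [KuMS] solved it when both parameters lie below an unspecified small constant. Binder and Kojar [BK] solved it when both lie below about $0.18$.

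### New results

**Theorem 1.** Let $\gamma_1,\gamma_2\in[0,\sqrt2]$, not both equal to $\sqrt2$. Let $X_1,X_2$ be copies of $X_{\mathbb T}$ and let $h_1,h_2$ be random positive continuous functions on $\mathbb T$, with an arbitrary joint law. Let $\mu_i$ be the probability measure proportional to $h_i\mathcal M_{\gamma_i}(X_i)$.

Almost surely there is a set $\mathcal X\subset\mathbb R/\mathbb Z$ of Hausdorff dimension less than $1$ such that, for every $\theta\notin\mathcal X$:

1. the pair $(\psi_{\mu_1},\psi_{\mu_2}(\cdot+\theta))$ has a welding, and $\Gamma$ is Hölder continuous;
2. the conformal map on each subcritical side is Hölder continuous on $\mathbb T$;
3. the curve is removable, so the welding is unique.

One can take $\mathcal X=\emptyset$ if $\gamma_1\gamma_2=0$ or if $\gamma_1^2+\gamma_2^2<2$.

**Corollary 2.** Almost surely, the circle homeomorphism defined by the normalised critical chaos is the conformal welding of a removable Jordan curve.

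**Theorem 3.** In Theorem 1 fix $\gamma_2<\sqrt2$, and let $\theta$ be uniform and independent of everything else. As $\gamma_1\uparrow\sqrt2$, the normalised maps $f_\pm$ and the curve $\Gamma$ converge uniformly, in probability, to those for $\gamma_1=\sqrt2$.

Through the factors $h_i$, the theorems cover every field with covariance $\log(1/|z-z'|)$ plus a smooth function. Such a field can be coupled to differ from $X_{\mathbb T}$ by a continuous function [JSW].

Part 2 of Theorem 1 fails on a critical side. If $\gamma_1=\sqrt2$ and $f_+$ were Hölder, Beurling's estimate would give $\mu_1(J)\le C|J|^c$ for all arcs $J$. But critical chaos is carried by a set of dimension zero [BKNSW].

We do not treat the corner $\gamma_1=\gamma_2=\sqrt2$, which for independent fields is the $\mathrm{SLE}_4$ case. Nor do we determine whether exceptional rotations ever occur.

### Method

We surround each point of the seam by many loops that cross it at points chosen from sets of bounded logarithmic energy. Lin and Rohde [LR] used gluing along such sets to weld dendrites.

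The simplest loops cross the seam twice. For parameter $\gamma$, the points at which they are unavailable on $u$ of the mass scales $e^{-1},\dots,e^{-n}$ have mass at most about $e^{-2u/\gamma^2}$. Since there are $e^n$ locations, this suffices for two subcritical measures and just fails at criticality.

The obstruction is a very short interval carrying a large mass. We jump over it with a loop that crosses the seam four times. The other measure must then also be regular at the far end of the jump, and we show that a subcritical measure is regular there often enough. Our estimates are uniform as $\gamma\uparrow\sqrt2$, so (1) gives the critical case.

Constants $C,c$ never depend on $n$. Where measurability is not evident, upper bounds refer to outer measure.

## 2. A deterministic criterion

Let $\mu$ be a diffuse measure on an interval or on $\mathbb T$. For a subset $E$ of an interval $J$ put
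$$\mathcal E_J(E)=\iint_{E\times E}\log\frac{e|J|}{|y-y'|}\,\mu(dy)\mu(dy')\ \ge\ \mu(E)^2 .$$
A *level* is an integer $k$, and we write $r=e^{-k}$. Let $A,M\ge1$. The following notions all refer to level $k$.

- An **$M$-bridge** is an interval $J$ divided into three consecutive intervals: a gate, the core, and a gate. Each gate has mass at most $Mr$ and contains a set $E$ with $\mu(E)\ge r/M$ and $\mathcal E_J(E)\le Mr^2$.
- A point $x$ is **$M$-simple** if it lies in the core of an $M$-bridge $J_0$ with $\mu(J_0)\le Mr$.
- A point $x$ is **$M$-pierced with far point $x'$** if there are $M$-bridges $J_0,J_1$ with
$$J_1\subset\operatorname{core}J_0,\qquad x\in(\operatorname{core}J_0)\setminus J_1,\qquad\mu(J_0\setminus\operatorname{core}J_1)\le Mr,$$
and $x,x'$ lie in different components of $J_0\setminus\operatorname{core}J_1$.
- A point $x$ is **$(A,M)$-good** if some interval $J$ has mass at least $Ar$ on each side of $x$ and contains a set $E$ with $\mu(J\setminus E)\le r/A$ and $\mathcal E_J(E)\le Mr^2$.

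Directly from the definition,
$$\text{points within mass }r\text{ of an }(A+1,M)\text{-good point are }(A,M)\text{-good.}\tag{2}$$
These notions are stable under densities bounded above and below, bi-Lipschitz maps, and bounded shifts of the level. Such changes turn $M$ into $CM$, and $(CA,M)$-good points into $(A,CM)$-good points.

Given a pair $(\psi_1,\psi_2)$, let $\mu_i$ be the image of Lebesgue measure under $\psi_i$, and identify $t\in\mathbb R/\mathbb Z$ with $\psi_i(t)$ on side $i$. A level is **$M$-successful at $t$** if, for some $M_1\le M$, one of the following holds:

- $t$ is $M_1$-simple for $\mu_1$ and $(4M_1,M)$-good for $\mu_2$;
- $t$ is $M_1$-pierced for $\mu_1$ with far point $t'$, and both $t$ and $t'$ are $(4M_1,M)$-good for $\mu_2$.

Let $\mathcal D_n$ be the partition of $\mathbb R/\mathbb Z$ into $\lceil ne^n\rceil$ equal arcs.

**Proposition 4.** Let pairs of homeomorphisms $(\psi_1^m,\psi_2^m)$ converge uniformly to a pair of homeomorphisms $(\psi_1,\psi_2)$. Suppose there are $\varepsilon>0$, $M$ and $n_0$ with the following property. For each $n\ge n_0$ and all large $m$, every arc of $\mathcal D_n$ contains a point at which at least $\varepsilon n$ of the levels $1,\dots,n$ are $M$-successful for the $m$-th pair.

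Then $(\psi_1,\psi_2)$ has a normalised welding with $\Gamma$ Hölder. If normalised weldings of the pairs $(\psi_1^m,\psi_2^m)$ are given, a subsequence of them converges uniformly to such a welding.

We need an estimate of classical type. Let $f$ be either map of a normalised welding, and let $J$ be an arc with $|J|\le1/10$. Let $z_J$ be the point of the domain of $f$ at radial distance $|J|$ from the midpoint of $J$. Put $d_J=|J||f'(z_J)|$.

**Lemma 5.** Let $E\subset J$ and $\lambda\ge2$. The points of $E$ whose radial segment of length $|J|$ is not mapped into $B(f(z_J),\lambda d_J)$ have $\mu$-mass at most $C(\mathcal E_J(E)/\log\lambda)^{1/2}$.

*Proof.* We may assume that $\lambda$ is large. Put $u=\log(1+|f-f(z_J)|/d_J)$. For a dyadic subarc $I$ of $J$, let $Q_I$ be its Whitney box and $o_I$ the oscillation of $u$ on $Q_I$. Koebe's theorems give $o_I\le C$ and $o_I^2\le C\int_{Q_I}|\nabla u|^2$. Summing over the boxes that meet $\{u\le\log\lambda\}$ and using injectivity,
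$$\sum o_I^2\le C\int_{|w|\le C\lambda}(1+|w|)^{-2}\,d^2w\le C\log\lambda .$$
Along an exceptional segment, $u$ rises from at most $C$ to at least $\log\lambda$. Hence $\frac12\log\lambda$ times the exceptional mass is at most $\sum o_I\,\mu(E\cap I)$. Now apply Cauchy–Schwarz and $\sum_I\mu(E\cap I)^2\le C\mathcal E_J(E)$. ∎

*Proof of Proposition 4.*

**Step 1: one loop.** Take a normalised welding of some pair, and a level $k$ that is successful at $t$. Each of the at most four intervals $J$ involved contains an interval $G$ of mass at most $Cr$, which contains a set of mass at least $cr$ and energy at most $Cr^2$. On side 1 take for $G$ a gate, and on side 2 take $G=J$.

The energy bound forces $|G|\ge c|J|$. So $|J|\le1/10$ for $k\ge k_0$, where $k_0$ depends only on $M$ and the moduli of continuity of the $\psi_i$.

Each gate on side 1 lies within mass $M_1r$ of $t$ or $t'$, and hence inside the good interval $J'$ of that point on side 2. Let $E'\subset J'$ be the associated set. From the set $E$ of the gate remove:

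- $J'\setminus E'$;
- the points within $r/(4M_1)$ of $t$;
- the two exceptional sets of Lemma 5, one for each side.

The first two items each cost at most $r/(4M_1)$. For $\lambda=\lambda(M)$ large, each exceptional set costs at most $r/(10M_1)$. Some point remains, and we choose one in each gate. This would still work if every set $E,E'$ lost mass $r/(10M_1)$ and the energies grew by an absolute factor.

For each interval $J$, join its two chosen points on its own side by two radial segments of length $|J|$ and a circular arc. The image of this path lies in $B(f(z_J),C\lambda d_J)$. The two or four image paths form a Jordan curve that surrounds $\Gamma([t-r/4M,\,t+r/4M])$. Let $J_k$ be the interval with the largest $d_J$, and call this value $d_k$. The loop has diameter at most $Cd_k$.

**Step 2: many loops.** The discs $B_k=B(z_{J_k},|J_k|/2)$ have bounded overlap. Indeed, suppose that several of them share a point. Their intervals have lengths comparable to a single number $l$ and lie within $Cl$ of each other. If $k'\ge k+C$, then $G_k\setminus G_{k'}$ keeps half the mass of the low-energy set in $G_k$, so one of its components has length at least $cl$. The pairs of endpoints of $G_k$ and $G_{k'}$ are therefore $cl$-separated, and only boundedly many such pairs fit.

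The image of $B_k$ has area at least $cd_k^2$ and lies within $Cd_k$ of $\Gamma(t)$. So each range $[s,2s]$ contains boundedly many of the $d_k$. Also $d_k\le C$ by the normalisation. If $\varepsilon n$ of the first $n$ levels are successful at $t$, some $d_k$ is therefore at most $Ce^{-cn}$. For the arc $P\in\mathcal D_n$ containing $t$, we get
$$\operatorname{diam}\Gamma(P)\le Ce^{-cn}.\tag{3}$$

**Step 3: approximation.** If no weldings are given, replace each $\psi_i^m$ by its piecewise linear interpolation on a fine mesh of $\mathbb R/\mathbb Z$. The new pair is bi-Lipschitz, so it has a welding [LV].

For a set $E\subset J$ used above, viewed in $\mathbb R/\mathbb Z$, keep only its part in those mesh intervals inside $J$ where it has density at least $1/2$. The lost mass tends to zero with the mesh.

For any two intervals $I,I'$, the average of $\log(1/|y-y'|)$ over $I\times I'$ is at most $C+\log(1/\operatorname{diam}(I\cup I'))$. So the retained set has energy at most $C\mathcal E_J(E)$ for the interpolated measure. Choose the mesh of the $m$-th pair fine enough for the finitely many sets needed for $n\le m$. Then Steps 1 and 2 apply to the interpolated pairs.

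**Step 4: the limit.** For each large $n$, (3) holds for all $P\in\mathcal D_n$ and all large $m$. Hence a subsequence of the $\Gamma^m$ converges uniformly to a Hölder function $\Gamma$. By the maximum principle, the $f_\pm^m$ converge uniformly to maps $f_\pm$ with $f_+\circ\psi_1=f_-\circ\psi_2=\Gamma$. The normalisation makes $f_-$ non-constant. Then $\Gamma$ and $f_+$ are non-constant, and both maps are conformal by Hurwitz's theorem.

Define $F(se^{2\pi it})$ as $f_+(s\psi_1(t))$ for $s\le1$ and as $f_-(s\psi_2(t))$ for $s\ge1$. This is a uniform limit of homeomorphisms of the sphere, so it is onto and has connected fibres. A point off $\mathbb T$ is isolated in its fibre, so that fibre is a single point. Every other fibre is a point or an arc of $\mathbb T$. Arcs are impossible, because a conformal map cannot be constant on a boundary arc. Thus $F$ is a homeomorphism. ∎

## 3. The chaos seen from a typical point

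### 3.1 Setting

Let $X$ have covariance $\log(1/|x-y|)$ on $I_0=[-1,1]$. Put $a=1-\gamma^2/2$, and let $\mu$ be $a^{-1}$ times the chaos of $X$.

Under the chart $x\mapsto(1+ix)/(1-ix)$, the circle field can be realised as $X$ plus a Gaussian constant $\xi$. So in this chart $\mathcal M_\gamma/a$ equals $e^{\gamma\xi}\mu$ times a deterministic density, bounded above and below uniformly in $\gamma$.

We work in one of two regimes.

- **(S)** The parameter $\gamma\in(0,\sqrt2)$ is fixed, and $p=2/\gamma^2$.
- **(C)** The parameter runs through a sequence in $[1.3,\sqrt2)$ increasing to $\sqrt2$, and $p=1$. All bounds are uniform along the sequence.

In both regimes, $\mathbb E\mu(I_0)^q\le C_q$ for $0<q<p$, and $1/\mu(I)$ is tight for each interval $I$. In (S) this is standard [RV]. In (C) it follows from (1), Hölder's inequality, and Remy's formula [R]
$$\mathbb E\mathcal M_\gamma(\mathbb T)^q=\Gamma(1-q\gamma^2/2)/\Gamma(a)^q,$$
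in which $\Gamma$ is Euler's function.

In (S), $\mu(I)$ also has all negative moments, and for $1<q<p$ one has $\mathbb E\mu(I)^q\le C|I|^{1+c}$ [RV]. Summing over dyadic intervals shows that $\mathbb E\,\mathcal E_{I_0}(I_0)^{1/2}<\infty$ and that the distribution function of $\mu$ is almost surely Hölder.

Let $\mu_*(dy)=|y|^{-\gamma^2}\mu(dy)$. Girsanov's theorem gives
$$\mathbb E\int G(x,\mu)\,\mu(dx)=a^{-1}\int\mathbb E\,G(x,\mu_*(\cdot-x))\,dx\tag{4}$$
whenever $G\ge0$ depends on the measure only in $I_0\cap[x-1,x+1]$.

We use the radial and lateral decomposition, as in [DMS]. Comparing covariances,
$$X(\pm e^{-s})=B_s+\sum_{m\ge1}(\pm1)^m m^{-1/2}U_m(s),\qquad s\ge0 .$$
Here $B$ is a Brownian motion, the $U_m$ are stationary Ornstein–Uhlenbeck processes with covariance $e^{-m|s-s'|}$, and all are independent. Put
$$V_s=as-\gamma B_s,\qquad \nu_j(\cdot)=e^{V_j}\mu_*(e^{-j}\,\cdot),\qquad \langle W\rangle=\{y:-\log|y|\in W\}.$$

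A *functional of the window* $[j,j+D]$ is a non-negative function of $(V_s-V_j,U(s))_{j\le s\le j+D}$. On $I_0$, each $\nu_j$ has the law of $\mu_*$, and its restriction to $\langle[0,D]\rangle$ is determined by this window. We write $o_j$ for the oscillation of $V$ on the window under discussion. It has Gaussian tails. The window $[j,j+1]$ is called *cell $j$*.

For non-negative functions $\Phi_i$ of $U$ on time intervals at mutual distance at least $d$,
$$\mathbb E\prod\Phi_i\le\prod\|\Phi_i\|_{\rho(d)},\qquad\rho(d)=\coth(d/2).\tag{5}$$
This is the checkerboard estimate of [GRS]. Indeed, by Nelson's theorem [N], the transition operator of $U$ over time $d$ is a contraction from $L^{1+e^{-d}}$ to $L^{1+e^d}$. Alternating this with Hölder's inequality gives (5).

Define the finite measure and the *floor* process
$$Q_n=a^{-1}\mathbb P\big(\,\cdot\cap\{\inf V\ge-n\}\big),\qquad \varphi_s=n\wedge\max\Big(\min_{[0,s]}V,\ \inf_{[s,\infty)}V\Big).$$
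We also write $Q_n$ for integration against this measure. Put $\Delta_s=V_s-\varphi_s\ge0$. The floor oscillates by at most $o_j$ on a window.

### 3.2 A product estimate

**Lemma 6.** Fix $\beta,\varepsilon>0$ and integers $d,D\ge1$. There is $\lambda>0$ with the following property. If $\Phi_j$ are functionals of windows $[j,j+D]$ at mutual distance at least $d$, and $\|\Phi_j\|_{\rho(d)}\le\lambda$, then
$$Q_n\prod_j\big(1+\Phi_je^{-\beta\Delta_j}\big)\le Ce^{\varepsilon n}.$$

*Proof.* Start $V$ at $v$ and kill it below $b\le v$. It survives forever with probability
$$1-e^{-2a(v-b)/\gamma^2}\le Ca(v-b).$$
Its Green density at $u\ge b$ is at most $2\gamma^{-2}(u\wedge v-b)$. So the expected number of integer times it spends in $[u,u+1]$ is at most
$$C(1+u\wedge v-b).\tag{6}$$
To see this, lower the barrier by one, and note that after each such time the path stays within distance one for a unit of time with probability at least $c$.

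Expand the product and consider the terms with $m$ indices $j_1<\dots<j_m$. Conditionally on $V$, (5) replaces each $\Phi_j$ by $G_j=\mathbb E[\Phi_j^\rho\mid V]^{1/\rho}$, where $\rho=\rho(d)$. This variable depends only on the increments of $V$ in its window, and $\mathbb E[G_j(1+o_j)]\le C\lambda$.

Put $k_i=\lfloor\varphi_{j_i}\rfloor\in[-n,n]$ and $v_i=V_{j_i}-k_i$, so that $0\le v_i\le\Delta_{j_i}+1$. Let $m'$ be the number of $j_i$ that precede the global minimum of $V$. The $k_i$ are non-increasing for $i\le m'$ and non-decreasing for $i>m'$. There are therefore at most $\binom{4n+1+m}{m}$ choices of $(m',k_1,\dots,k_m)$.

Fix one choice, and sum over the times using the Markov property. Number the gaps around the windows $0,\dots,m$, the last being infinite. In gap $i$ the path stays above $k_{i+1}$ if $i<m'$, above $-n$ if $i=m'$, and above $k_i$ if $i>m'$. For $i<m$, sum over $j_{i+1}$ with $v_{i+1}$ in a given unit interval. By (6), in the three cases this costs at most
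$$C(1+v_{i+1}),\qquad Cn(1+v_{i+1}),\qquad C(1+v_i+o_{j_i}).$$
The last gap costs at most $Ca(1+v_m+o_{j_m})$, with an extra factor $n$ if $m'=m$.

Each index thus contributes at most $C\lambda\sum_{v\ge0}(1+v)^2e^{-\beta v}$, and the factor $a$ cancels the normalisation of $Q_n$. The total is at most
$$Cn\sum_m\binom{4n+1+m}{m}(C\lambda)^m=Cn(1-C\lambda)^{-4n-2}.\qquad∎$$

For functionals of all the cells, separate even and odd $j$ by Cauchy–Schwarz. Since $\rho(1)<3$,
$$Q_n\prod_{j\ge0}\big(1+\Phi_je^{-\beta\Delta_j}\big)^{1/2}\le Ce^{\varepsilon n}\quad\text{if }\sup_j\|\Phi_j\|_3\text{ is small.}\tag{7}$$

### 3.3 Heavy levels

Call a level $k\in[-n,n]$ **$\ell$-heavy** if $\mu_*\langle\{\varphi\ge k\}\rangle>e^{\ell-k}$. For a time interval $W$, define its weight
$$w(W)=\mu_*\langle W\rangle\exp\big(\max_W\varphi\big).$$
If $W\subset[j,j+D]$ and $Z_j=e^{V_j}\mu_*\langle W\rangle$, then
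$$w(W)\le Z_je^{o_j}e^{-\Delta_j}.\tag{8}$$
Put $\omega(y)=\sum_{i\ge0}\min(1,ye^{-i})$. Then
$$\log(1+y)\le\omega(y),\qquad e^{q\omega(y)}\le1+C_q(y^q+y^{q\wedge1}).\tag{9}$$

Suppose that a family of intervals $W$ covers $\{\varphi\ge k\}$. If $k$ is $\ell$-heavy, then
$$H_\ell(k):=\sum_{W:\ \max_W\varphi\ge k}\min\big(1,e^{k-\ell}\mu_*\langle W\rangle\big)\ge1 .$$
On the other hand,
$$\sum_kH_\ell(k)\le\sum_W\omega(e^{-\ell}w(W)).\tag{10}$$
In particular, $T=\sum_j\omega(e^{-\ell}w([j,j+1]))$ bounds the number of $\ell$-heavy levels. By (7)–(9) with $q=1/4$, for every $\varepsilon>0$ and all large $\ell$,
$$Q_ne^{T/8}\le Ce^{\varepsilon n}.\tag{11}$$

In (S), define $w^*$ and $T^*$ by replacing the mass of cell $j$ with the square root of its energy relative to $[-e^{-j},e^{-j}]$. The same proof gives (11) for $T^*$.

### 3.4 Bridges

For $1\le k\le n$, let $\tau_k$ be the last visit of $V$ to $k$. For $-n\le k\le0$, let $\tau_k$ be the first visit, if there is one. Put $j(k)=\lfloor\tau_k\rfloor$. Then $\{\varphi\ge k\}=[\tau_k,\infty)$ for $k\ge1$, and $\{\varphi\ge k\}\supset[0,\tau_k]$ for $k\le0$.

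Let $\mathcal N_M$ be events of cell $0$ whose probabilities tend to $1$ uniformly as $M\to\infty$. Let $N$ count the levels $k$ such that cell $j(k)$ fails the shifted event. For every $K$ and $\varepsilon>0$, and all large $M$,
$$Q_ne^{KN}\le Ce^{\varepsilon n}.\tag{12}$$
Indeed, cell $j$ contains at most $1+o_j$ of the times $\tau_k$, and $\Delta_j\le2o_j$ if it contains one. So (12) follows from (7) with $\beta=1$ and $\Phi_j=e^{2K(1+o_j)+2o_j}\mathbf 1_{\{\text{cell }j\text{ fails}\}}$.

The next lemma converts bounds under $Q_n$ into bounds on $\mu$.

**Lemma 7.** Let $\mathcal S$ be a translation-invariant property of a point and of the measure within distance $1/2$ of it. For every $K$,
$$\mathbb E\big[\mu\{x\in[-\tfrac12,\tfrac12]:\mathcal S\};\ \mu(I_0)\le e^{n/2}\big]\le Q_n\big((0,\mu_*)\text{ has }\mathcal S\big)+C_Ke^{-Kn}.$$

*Proof.* By (4), it suffices to bound $a^{-1}\mathbb P(\inf V<-n,\ \mu_*[-\frac12,\frac12]\le e^{n/2})$. Take
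$$\mathcal N_M=\{o_0\le M,\ \mu_*\langle[0,1]\rangle\ge1/M\}.$$
Suppose that $\inf V\in[-n',-n'+1)$ with $n'>n$, and that $n$ is large. Every level $k\in(-n',-3n'/4]$ then has a failing cell. Otherwise that cell would have index at least $1$ and mass at least $e^{-k-M}/M>e^{n/2}$. Thus $N\ge n'/5$. Apply (12) with $n'$ in place of $n$, and sum over $n'$. ∎

Call cell $j$ **$M$-nice** if $o_j\le M$ and, for $\nu_j$, the interval $I_0$ is an $M$-bridge at level $0$ whose gates are the components of $\langle[0,1]\rangle$.

**Lemma 8.** The probability that a cell is $M$-nice tends to $1$ uniformly as $M\to\infty$.

*Proof.* In (S) this follows from finiteness of the energy. In (C), put
$$P(x)=\int_{|y-x|\le1/2}\log\frac{2e}{|x-y|}\,\mu(dy).$$
For $\mu_*$ we have $P(0)\le\sum_j(j+3)e^{-V_j}\nu_j\langle[0,1]\rangle$. By reflection and Girsanov's theorem, for $j\ge1$ the density at $v$ of $V_j$, killed below $-n$, is at most $Cn(v+n)j^{-3/2}e^{av/\gamma^2}$. Since $a/\gamma^2<1/4$,
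$$Q_nP(0)^{1/4}\le C\sum_j(j+3)^{1/4}\,\mathbb E\Big[(1+n+V_j)e^{-V_j/4};\ \min_{[0,j]}V\ge-n\Big]\le C_n .$$
Apply Lemma 7 with $n$ large and then $M$ large. It shows that $\mu\{x\in[-\frac12,\frac12]:P(x)>M\}\to0$ in probability, uniformly.

The sets $\pm[e^{-1},\frac12]\cap\{P\le M\}$ therefore have mass bounded below with high probability. Their energies are at most $M\mu(I_0)$. Finally, $\mu$ and $\mu_*$ are comparable on $\langle[0,1]\rangle$. ∎

From now on, $N$ refers to niceness. Given $M$ and an integer $s_0\ge1$, call level $k$ **regular** if cell $j(k)$ is $M$-nice and $j(k)\ge s_0$. Then $[-e^{-j(k)},e^{-j(k)}]$ is an $Me^{2M}$-bridge for $\mu_*$ at level $k$. At most $N+(1+M)s_0$ of the visited levels are irregular.

Call an event *negligible* if its $Q_n$-measure is $O(e^{-(p+2)n})$. By (12), for every $\varepsilon>0$ there is $M$ such that, for each $s_0$, at most $\varepsilon n$ visited levels are irregular outside a negligible event.

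## 4. The main estimates

In statements under $Q_n$, the notions of Section 2 refer to $\mu_*$, with all intervals inside $[-\frac12,\frac12]$.

### 4.1 Simple levels and good levels

**Proposition 9.** Let $0<q<p$ and $\varepsilon>0$. For $\ell$ or $M$ large enough, each of the following counts $b$ of levels in $[1,n]$ satisfies
$$Q_n(b\ge u)\le Ce^{-qu+\varepsilon n}\qquad(u\ge0).$$

(a) The number of $\ell$-heavy levels.

(b) The number of levels at which $0$ is not $M$-simple.

(c) In (S), for any given $A$, the number of levels at which $0$ is not $(A,M)$-good. The good intervals may be required to have length at most $e^{-3}$.

*Proof.* It suffices to obtain $O(\varepsilon)$ in place of $\varepsilon$. Choose $d$ with $q\rho(d)<p$. By (11) there are $\ell_0$ and $K$ such that, with $\ell=\ell_0$, we have $T\le Kn$ outside a negligible event. Choose $D\ge3$ with $(d+2)K\le\varepsilon(D+d)$, and put $s_0=D+d$.

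Given a residue class modulo $s_0$, the *blocks* are the intervals $[j+1,j+D-1]$ with $j\ge0$ in that class. The *buffers* are the cells of index at least $s_0$ that are not contained in a block. Each cell of index at least $s_0$ is a buffer for exactly $d+2$ classes. By averaging, some class satisfies
$$\sum_{\text{buffers}}\omega(e^{-\ell}w)\le\varepsilon n\qquad\text{for all }\ell\ge\ell_0.\tag{13}$$
For each fixed class and large $\ell$, Lemma 6 with (8) and (9) gives
$$Q_n\exp\Big(q\sum_{\text{blocks}}\omega(e^{-\ell}w)\Big)\le Ce^{\varepsilon n}.$$
Blocks and buffers cover $\{\varphi\ge k\}$ for every regular $k\ge1$. Hence (10), (13) and a union bound over the classes prove (a).

At a regular level that is not $\ell$-heavy, the point $0$ is $M$-simple for large $M$. This proves (b).

For (c), choose an integer $g$ such that $e^{\ell-g}\le1/A$ and such that the gates of a regular level $k-g$ have mass at least $Ae^{-k}$. Suppose that $g<k\le n-g$, that $k-g$ is regular, and that $k+g$ is not $\ell$-heavy. Let $J$ be the bridge of level $k-g$, and let
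$$E=\langle[j(k-g),\,j(k+g)+1]\rangle .$$
The mass conditions for goodness hold. It remains to bound the energy for all but $O(\varepsilon)n$ of these $k$.

Enlarge $K$ and $\ell$ so that $\tau_n\le Kn$ and $T^*\le Kn$ outside a negligible event. The first bound uses the fixed positive drift of $V$. At most $2gKn/\Lambda$ values of $k$ have $j(k+g)-j(k-g)>\Lambda$.

Also, at most $Kn/(\Lambda-\ell)$ cells have $w^*>e^\Lambda$. A given cell $i$ is used by boundedly many $k$. Either $i=j(k-g)$, in which case the cell is nice, or $j(k-g)<i\le j(k+g)$, which allows at most $2g$ values of $k$.

Take $\Lambda$ large and discard all these $k$. For each remaining $k$, the set $E$ consists of at most $\Lambda+1$ cells. Each has energy at most $(1+\Lambda)e^{2(\Lambda+g-k)}$ relative to $J$. The kernel of $\mathcal E_J$ is positive definite, so the triangle inequality gives $\mathcal E_J(E)\le Me^{-2k}$. ∎

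### 4.2 A large mass comes from one short interval

Let $D\ge3$ and $S=\langle[1,D-1]\rangle$. For a measure $\nu$, put $Z=\nu(S)$. Let $F$ be the number of integers $k\in[-\log Z,0]$ for which there is **no** $M$-bridge $J\subset\{e^{-D}<|y|<\frac12\}$ at level $k$ with
$$\nu(S\setminus\operatorname{core}J)\le Me^{-k}.$$

**Lemma 10.** In (C), for every $D$ and $\alpha\in(0,1)$ there is $M$ such that $\mathbb E[Z^\alpha e^{F/32}]\le C$ for $\nu=\mu_*$.

*Proof.* Since $\mu$ and $\mu_*$ are comparable on the region concerned, we may take $\nu=\mu$. We may also restrict to $Z\ge1$. By (4), it suffices to bound
$$\sum_{n\ge1}Q_n\big[Z^{\alpha-1}e^{F/32};\ Z\ge1,\ \inf V<-n+1\big]\tag{14}$$
uniformly over $x\in S$. Here $Z$ and $F$ are computed for $\mu_*(\cdot-x)$.

Use $s_0=D$ in the definition of regular levels. On the event in (14), every level in $(-n,0]$ is visited. If such a level is regular and not $\ell$-heavy, its bridge has the required property for large $M$. Indeed, the mass outside its core is at most $\mu_*\langle[0,\tau_k]\rangle$ plus the mass of the gates.

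Since $\varphi\ge-n$, we have $e^{-n}Z\le\sum_jw([j,j+1])$. By (9), $(\log Z-n)^+\le T+C$. Therefore
$$F\le N+2T+C .$$

At each regular level, at least one of the two gates lies in $S$. Using the lowest regular level in $(-n,0]$ gives $Z\ge e^{n-N-C}$. If there is no such level, this bound follows from $Z\ge1$.

By Cauchy–Schwarz, the $n$-th term of (14) is at most
$$Ce^{-(1-\alpha)n}\,(Q_ne^{4N})^{1/2}\,(Q_ne^{T/8})^{1/2}.$$
This is summable by (11) and (12) with $\varepsilon=(1-\alpha)/2$. ∎

### 4.3 If few levels are simple, most are pierced

A **comb** at $x$ is a finite family $\mathcal C$ of *teeth* $(x_i,k_i)$ with $1\le k_i\le n$. Its length is
$$\operatorname{len}\mathcal C=\sum_i\big(k_i+\log\mu[x,x_i]\big)^+ ,$$
where $\mu[x,x_i]$ is the mass between the two points. On the circle we use the lighter of the two arcs.

The comb **$M$-pierces** level $k$ if, for some tooth with $k_i\ge k$, the point $x$ is $M$-pierced at level $k$ with far point $x_i$. It **$(A,M)$-spoils** level $k$ if $x$, or some $x_i$ with $k_i\ge k$, is not $(A,M)$-good at level $k$. Only levels in $[1,n]$ are counted.

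**Proposition 11.** In (C), for every $\eta\in(0,1)$ there are $c_1>0$ and $M_1$ with the following property. For every $\delta>0$ and all large $M_0$, the implication below holds outside an event of $Q_n$-measure at most $Ce^{-(1+c_1)n}$.

If $0$ fails to be $M_0$-simple at $(1-c_1)n$ or more levels in $[1,n]$, then some comb at $0$ has at most $\delta n$ teeth, has length at most $(1+\eta)n$, and $M_1$-pierces at least $(1-\eta)n$ levels.

It is important that $M_1$ does not depend on $\delta$.

*Proof.* Put $c_1=\varepsilon=\eta/400$ and $q=1-\varepsilon$. Choose $d$ and $\rho_1$ with $\rho(d)<\rho_1<1/q$. Use the blocks and buffers from the proof of Proposition 9.

Let $Z_j,F_j$ be the variables of Lemma 10 for $\nu_j$, with $\alpha=q\rho_1$. By that lemma and Hölder's inequality, $(Z_je^{o_j})^qe^{(F_j+o_j)/64}$ is bounded in $L^{\rho(d)}$. Put
$$\Sigma_1=\sum_{\text{blocks}}\omega(e^{-\ell_1}w),\qquad\Sigma_2=\sum_{\text{blocks with }w\ge e^{\ell_1}}(F_j+o_j).$$
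For $\ell_1$ large, Lemma 6 with (8) and (9) gives $Q_ne^{q\Sigma_1+\Sigma_2/64}\le Ce^{\varepsilon n}$.

Outside an event of the permitted size, at most $\varepsilon n$ levels are irregular, and some residue class satisfies both (13) and
$$q\Sigma_1+\Sigma_2/64\le(1+2\varepsilon)n .\tag{15}$$
In particular $\Sigma_1\le(1+4\varepsilon)n$.

Now take $\ell$ much larger than $\ell_1$. Take $M_0$ so large that $0$ is $M_0$-simple at every regular level that is not $\ell$-heavy. Under the hypothesis, the set $\mathcal H$ of regular $\ell$-heavy levels in $[1,n]$ has at least $(1-2\varepsilon)n$ elements.

Define $H_{\ell_1}$ using the blocks and buffers. It is at least $1$ on $\mathcal H$, while
$$\sum_kH_{\ell_1}(k)\le\Sigma_1+\varepsilon n\le(1+5\varepsilon)n .$$
It follows that $\Sigma_1\ge(1-3\varepsilon)n$, and then (15) gives $\Sigma_2\le384\varepsilon n$. It also follows that at most $7\varepsilon n$ levels of $\mathcal H$ have $H_{\ell_1}\ge2$. Discard these levels. By (13), a buffer contributes a term equal to $1$ at no more than $\varepsilon n$ levels. Discard these too.

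For each remaining $k\in\mathcal H$, exactly one term of $H_{\ell_1}(k)$ equals $1$, and it comes from a block. We say that this block *owns* $k$. The other blocks and buffers meeting $[\tau_k,\infty)$ have total mass less than $e^{\ell_1-k}$. The owner therefore has mass at least $e^{\ell-1-k}$ and weight at least $e^{\ell-1}$. So there are at most $2n/(\ell-1-\ell_1)$ owners.

Consider an owner with window $[j,j+D]$. At most $1+o_j$ of its levels have $\tau_k\ge j$. For the others, $\lceil k-V_j\rceil\in[-\log Z_j,0]$. For all but $F_j$ of these, rescaling gives a bridge $J_1$ at level $k$, contained in $\{0<|y|<e^{-j}\}$, whose core contains all but $Ce^{-k}$ of the mass of the block.

Let $J_0$ be the bridge of the regular level $k$. Then $J_1\subset\operatorname{core}J_0$ and $\mu_*(J_0\setminus\operatorname{core}J_1)\le Ce^{-k}$. Thus $0$ is $M_1$-pierced at level $k$, with $M_1$ independent of $\ell$.

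As far point we take $\pm e^{-j}$, on the side of $J_1$. For $\ell$ large, $J_1$ carries more than half the mass of the block, so this side does not depend on $k$.

Give each owner that pierces a level one tooth, consisting of this far point and the largest level it pierces. The mass between $0$ and the far point is at most twice the mass of the block. The tooth therefore has length at most
$$\log(2w)\le\omega(e^{-\ell_1}w)+\ell_1+1 .$$
For $\ell$ large, the comb has at most $\delta n$ teeth, has length at most $(1+5\varepsilon)n$, and pierces at least $(1-400\varepsilon)n$ levels. ∎

### 4.4 Combs in a subcritical measure

We now work in (S). Fix $1/p<\sigma_0<\sigma<1$.

**Lemma 12.** There is $c>0$ such that for every $A$ there are $M$ and $C$ with the following property. With probability at least $1-Ce^{-cn}$, every $x\in[-\frac12,\frac12]$ is $(A,M)$-good for $\mu$ at all but $\sigma_0n$ of the levels $1,\dots,n$, with intervals of length at most $e^{-3}$.

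*Proof.* Suppose that some $x$ violates this. By (2), every point within mass $e^{-n}$ of $x$ violates it with $A+1$ in place of $A$. Outside an exponentially unlikely event, we have $\mu[-\frac12,\frac12]\ge e^{-n}$ and $\mu(I_0)\le e^{n/2}$. The violating points then have mass at least $e^{-n}$.

By Lemma 7, Proposition 9(c) and Markov's inequality, this has probability at most $Ce^{(1-q\sigma_0+\varepsilon)n}$. Take $q$ close to $p$ and $\varepsilon$ small. ∎

**Proposition 13.** For every $\eta>0$ there is $c_2>0$ such that for every $A$ there are $M$ and $\Lambda$ with the following property. Outside an event of $Q_n$-measure at most $Ce^{-c_2n}$, every comb $\mathcal C$ at $0$ with teeth in $[-e^{-1},e^{-1}]$ $(A,M)$-spoils at most
$$\sigma\operatorname{len}\mathcal C+\eta n+\Lambda\,\#\mathcal C$$
levels.

*Proof.* Let $R_j$ be the least integer $R\ge1$ such that $\nu_j$ has the following two properties.

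- Both components of $\langle[2,3]\rangle$ have mass at least $e^{-R}$.
- For every integer $L\ge R$, each point of $\langle[1,2]\rangle$ is $(A',M')$-good at all but $\sigma_0L$ of the levels $1,\dots,L$, with intervals of length at most $e^{-3}$.

Take $A'=eA$ and $M'$ large. Then $R_j$ is a functional of $[j,j+3]$. By Lemma 12 it has an exponential tail whose rate does not depend on $A$. For $M$ large, goodness for $\nu_j$ at level $\lceil k-V_j\rceil$ implies $(A,M)$-goodness of the corresponding point for $\mu_*$ at level $k$.

Choose $K_0$ such that $\sigma_0(L+1)\le\sigma(L-R)$ whenever $R\ge1$ and $L\ge K_0R$. We discard four sets of levels. Each has at most $\eta n/4$ elements outside an event of measure $Ce^{-cn}$, with $c$ independent of $A$.

1. *Levels at which $0$ is not $(A+1,M)$-good.* Use Proposition 9(c).

2. *Levels $k\le n-\ell$ such that $k+\ell$ is $\ell$-heavy.* Here $\ell$ is a large integer. Use Proposition 9(a).

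3. *Levels $k$ that $V$ revisits after reaching $k+\Lambda_0$.* Here $\Lambda_0$ is a large integer. Let $\delta_i$ be the depth to which $V$ falls below $i$ between its first visits to $i$ and $i+1$. These variables are i.i.d. with exponential tails. Unless $\delta_i\ge i/2$ for some $i>2n$, the count is at most $\sum_{i\le2n}\delta_i\mathbf 1_{\{\delta_i\ge\Lambda_0\}}$. Chernoff's bound applies.

4. *Levels in $[V_j,V_j+K_0R_j]$ for some $j$ with $R_j>\Lambda_0$.* Outside an exponentially unlikely event, only $j\le Kn$ have $V_j\le n$. Put $R_j'=R_j\mathbf 1_{\{R_j>\Lambda_0\}}$. Apply Hölder's inequality over residues modulo $4$, then (5) and the independence of the increments of $V$. This gives
$$\mathbb E\exp\Big(c'\sum_{j\le Kn}R_j'\Big)\le\|e^{c'R_0'}\|_{12}^{Kn+1}.$$
Fix $c'$ small, independently of $A$. The norm tends to $1$ as $\Lambda_0\to\infty$, so Chernoff's bound applies again.

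Now consider a tooth $(x_i,k_i)$ with $x_i\in\langle[j+1,j+2]\rangle$. Put $u=-\log\mu_*[0,x_i]$, so that $u\le V_j+R_j$. Put $h=\inf_{s\ge j}V_s$. We count the undiscarded levels $k\le k_i$ at which $x_i$ is not good.

There are none with $k\le u$, by (2) and item 1. There are none with $u<k\le(h\wedge n)-\ell$, because $k+\ell$ would then be $\ell$-heavy. By item 3, there are at most $\ell+\Lambda_0+2$ others with $k\le V_j$.

For the levels above $V_j$, put $L=k_i-V_j$. If $L\le K_0R_j$, item 4 leaves at most $K_0\Lambda_0+1$ of them. Otherwise their number is at most
$$\sigma_0(L+1)\le\sigma(L-R_j)\le\sigma(k_i-u).$$
Summing over the teeth completes the proof. ∎

## 5. Proofs of the theorems

### Proof of Theorem 1

By reflection in $\mathbb T$ we may assume $\gamma_2\le\gamma_1$. If $\gamma_1=\sqrt2$, choose parameters increasing to $\sqrt2$ along which (1) holds almost surely. Let $\mu_1^m\to\mu_1$ be the corresponding probability measures. Otherwise put $\mu_1^m=\mu_1$.

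**Step 1: transfer to the circle.** Cover $\mathbb T$ by the images of $[-\frac12,\frac12]$ under four rotations of the chart of §3.1. Let $\Omega_K$ be the event that, for $\mu_2$ and all the $\mu_1^m$:

- the densities with respect to the reference measures $\mu$ of these charts lie in $[1/K,K]$;
- the reference measures have mass at most $K$;
- every arc of length $1/10$ has mass at least $1/K$.

Almost surely some $\Omega_K$ occurs, so we fix $K$ and work on $\Omega_K$. Passing to the circle changes the constants of Section 2 by bounded factors, and changes the length of a comb by at most $C$ per tooth.

By Lemma 7, each bound of Propositions 9, 11 and 13 that we use becomes a bound on the expected Lebesgue measure of an exceptional subset of $\mathbb R/\mathbb Z$. There are $O(n)$ such sets for each $n$. Divide the measure of each by $e^{\varepsilon n}$ times its bound, and sum over all the sets and all $n$. The sum $\Xi_m$ satisfies
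$$\sup_m\mathbb E[\Xi_m;\Omega_K]<\infty.$$
By Fatou's lemma, $\Xi_m$ is almost surely bounded along a random subsequence. Along it, all these bounds hold pathwise, up to a random constant and a factor $e^{\varepsilon n}$.

For $\gamma_2>0$, Proposition 13 extends to combs with teeth anywhere on the circle. A tooth not covered by that proposition is at mass distance at least $1/K$ from the base point, so its length is at least $k_i-\log K$. By Lemma 12 and Borel–Cantelli, for large $n$ such a tooth spoils at most $\sigma_0k_i$ levels if $k_i\ge\eta n$. The teeth with $k_i<\eta n$ together spoil at most $\eta n$ levels. So, outside the exceptional set, every comb spoils at most
$$\sigma\operatorname{len}\mathcal C+2\eta n+\Lambda\,\#\mathcal C\tag{16}$$
levels, after enlarging $\Lambda$.

If $\gamma_2=0$, every point is $(A,M)$-good for $\mu_2$ at all but boundedly many levels. Then (16) holds everywhere for large $n$, say with $\sigma=1/2$.

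**Step 2: failing pairs when $\gamma_1=\sqrt2$.** Choose the constants in the following order, always in their circle versions.

- Put $\eta=(1-\sigma)/6$. Take $c_1,M_1$ from Proposition 11 and $c_2$ from Proposition 13.
- Put $A_1=4M_1+1$, and take the corresponding $\Lambda$ in (16).
- Take $\delta$ so small that all per-tooth errors for $\delta n$ teeth total at most $\eta n$.
- Put $\zeta=\min(c_1,c_2/2)$, fix $q\in(1,2/\gamma_2^2)$, and take $\varepsilon$ small.
- Take $M_0$ large enough for Proposition 11, and for Proposition 9(b) with exponent $1-\varepsilon$.
- Put $A_0=4M_0+1$, and take $M\ge M_0,M_1$ large enough for all the goodness estimates.

Say that $(t_1,t_2)$ *fails* if fewer than $\varepsilon n$ levels in $[1,n]$ satisfy one of the following conditions:

- $t_1$ is $M_0$-simple for $\mu_1^m$, and $t_2$ is $(A_0,M)$-good for $\mu_2$;
- $t_1$ is $M_1$-pierced for $\mu_1^m$ with far point $t_1'$, and both $t_2$ and $t_2+t_1'-t_1$ are $(A_1,M)$-good for $\mu_2$.

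We claim that, along the subsequence and for large $n$,
$$\operatorname{Leb}\{(t_1,t_2)\text{ fails}\}\le Ce^{-(1+c)n},\tag{17}$$
with $c>0$ and a random constant $C$.

Let $b_1(t_1)$ count the levels that are not $M_0$-simple, and let $b_2(t_2)$ count those that are not $(A_0,M)$-good. Failure implies $b_1+b_2\ge(1-\varepsilon)n$. By Proposition 9, the failing pairs with $b_1<(1-\zeta)n$ have measure at most
$$C\sum_{u<(1-\zeta)n}e^{-u-q(n-u)+O(\varepsilon)n}\le Ce^{-n-(q-1)\zeta n+O(\varepsilon)n}.$$

Now suppose that $b_1\ge(1-\zeta)n$. Except for $t_1$ in a set of measure $Ce^{-(1+c_1-\varepsilon)n}$, Proposition 11 supplies a comb at $t_1$. Translate it to $t_2$, which preserves its length. If (16) holds at $t_2$, the number of levels that are pierced and not spoiled is at least
$$(1-\eta)n-\sigma(1+\eta)n-3\eta n\ge\eta n .$$
Such a pair does not fail. The remaining pairs, for which $b_1\ge(1-\zeta)n$ and (16) is violated, have measure at most $Ce^{-(1-\zeta)n-c_2n+O(\varepsilon)n}$. For small $\varepsilon$ this proves (17).

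We have only multiplied pathwise bounds on Lebesgue measures. No independence of the two fields is needed.

**Step 3: failing pairs when $\gamma_1<\sqrt2$.** Use only the first condition in the definition of failure. Proposition 9 now holds on both sides with exponents $q_i\in(1,2/\gamma_i^2)$, trivially so on a side with $\gamma_i=0$. Then $b_1+b_2\ge(1-\varepsilon)n$ gives (17) directly.

**Step 4: rotations.** Call a square $P\times P'$, with $P,P'\in\mathcal D_n$, *bad* if all its points fail. By (17) there are at most $Cn^2e^{(1-c)n}$ bad squares. Pass to a further subsequence so that, for each $n$, the collection of bad squares is eventually independent of $m$.

Let $\mathcal X_n$ be the set of differences $t_2-t_1$ over these squares, and put $\mathcal X=\limsup_n\mathcal X_n$. Each $\mathcal X_n$ is covered by $Cn^2e^{(1-c)n}$ arcs of length $2e^{-n}$. Hence $\dim_H\mathcal X<1$.

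Let $\theta\notin\mathcal X$, let $n$ be large, and then let $m$ be large. For every $P\in\mathcal D_n$ there is a pair that does not fail, with $t_1\in P$ and $|t_2-t_1-\theta|\le e^{-n}$. By (2), at least $\varepsilon n$ levels are $M$-successful at $t_1$ for $(\psi_{\mu_1^m},\psi_{\mu_2}(\cdot+\theta))$. Proposition 4 now gives part 1.

On a subcritical side $\psi_{\mu_i}^{-1}$ is Hölder, which gives part 2. By the Hardy–Littlewood theorem, that side of the curve is a Hölder domain. Jones and Smirnov [JS] proved that the boundary of a simply connected domain with a Hölder Riemann map is removable. This gives part 3.

**Step 5: the cases without exceptional rotations.** Suppose that $\gamma_1=\sqrt2$ and $\gamma_2=0$. Then $b_2$ is bounded and (16) holds everywhere. So failure forces $t_1$ into the exceptional set of Proposition 11. For large $n$, this set is too small to contain an arc of $\mathcal D_n$.

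Suppose instead that $\gamma_1^2+\gamma_2^2<2$. Choose the $q_i$ with $1/q_1+1/q_2<1$. The set $\{b_i\ge(1+3\varepsilon)n/q_i\}$ has measure at most $Ce^{-(1+\varepsilon)n}$, so it contains no arc of $\mathcal D_n$ for large $n$. For small $\varepsilon$, every square then contains a pair with $b_1+b_2<(1-\varepsilon)n$.

In both cases there are no bad squares for large $n$, so $\mathcal X=\emptyset$. ∎

Corollary 2 is the case $\gamma_1=\sqrt2$, $\gamma_2=0$, $h_1=h_2=1$.

### Proof of Theorem 3

By Theorem 1, each of the weldings concerned exists and is unique almost surely. Suppose that convergence fails. Then there are $\delta>0$ and a sequence of parameters along which the $m$-th welding is at distance more than $\delta$ from the critical one with probability more than $\delta$. We may assume that (1) holds almost surely along this sequence.

Choose $K$ with $\mathbb P(\Omega_K^c)<\delta/4$. On $\Omega_K$, the constant in (17) is at most $C(1+\Xi_m)^2$, and these variables are tight. Given the measures, the uniform rotation $\theta$ is therefore a difference in a bad square of order $n$ with probability at most $C(1+\Xi_m)^2n^2e^{-cn}$. This holds for all $n$ beyond a random threshold that does not depend on $m$.

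Hence there is a deterministic $n_0$ such that, for every $m$, the following event has probability at least $\delta/2$: $\Omega_K$ occurs, the distance exceeds $\delta$, and $\theta$ avoids the bad squares of the $m$-th pair for all $n\ge n_0$.

With positive probability this event occurs for infinitely many $m$. By Proposition 4, a subsequence of those weldings converges uniformly to a normalised welding of the critical pair. By uniqueness the limit is the critical welding, which is a contradiction. ∎
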